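\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kb}{\overline K}
\newcommand{\van}{\mathrm{van}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Coker}{\mathrm{Coker}\,}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}

\title{Clemens--Schmid sequence in mixed characteristic:\\ reduction to a single weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth ample divisor in an arbitrary smooth projective variety over a $p$-adic field, we prove the weight-monodromy conjecture for the vanishing cohomology up to an error of one unit, both $\ell$-adically and $p$-adically. We then prove that excluding inertia invariants in the one remaining weight is equivalent to the weight-monodromy conjecture for all smooth projective varieties.
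\end{abstract}

\section{Introduction}

For a projective semistable family over a complex disk, the Clemens--Schmid sequence computes the kernel and the cokernel of the monodromy operator $N$ from the special fiber. Its exactness comes from the agreement of the monodromy filtration with the weight filtration. Chiarellotto and Tsuzuki \cite{CT} obtained the $p$-adic sequence for a family over a curve over a finite field, where the two filtrations agree by a theorem of Crew.

Now let $K$ be a finite extension of $\Q_p$, and let $\mathcal Z$ be a proper strictly semistable $\OO_K$-scheme with fibers $Z$ and $Z_s$. There is still a complex
\begin{equation}\label{CS}
\cdots\to H^m(Z_s)\to H^m(Z)\xrightarrow{N}H^m(Z)(-1)\to H^{m+2}_{Z_s}(\mathcal Z)\to H^{m+2}(Z_s)\to\cdots .
\end{equation}
This is classical for $\ell$-adic cohomology, $\ell\ne p$. For $\ell=p$, with Hyodo--Kato and rigid cohomology, it is due to Binda, Gallauer and Vezzani \cite{BGV}. Exactness would follow from the weight-monodromy conjecture of Deligne, Jannsen and Fontaine. The conjecture says that, in every Jordan block of $N$ on $H^m(Z)$, the average of the Frobenius weights is $m$. We call this average the \emph{center} of the block.

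The conjecture is known in dimension at most two \cite{RZ}, \cite{Mo}, and for $p$-adically uniformized varieties \cite{It}. Scholze proved it for complete intersections in toric varieties \cite{Sc}, and Binda, Kato and Vezzani proved the $p$-adic version of his theorem \cite{BKV}. Later work treats complete intersections in abelian varieties \cite{We}, hyper-K\"ahler varieties \cite{IZ}, and degenerations whose log special fiber lifts to characteristic zero \cite{Na}. Each of these results needs a special ambient space, a special motive or a special reduction.

\bigskip

We allow an arbitrary ambient variety and arbitrary reduction. Let $X$ be smooth and projective of dimension $d+r$ over $\Kb$. Let $Z\subset X$ be the zero scheme of a section of an ample vector bundle of rank $r$, and assume that $Z$ is smooth of dimension $d$. Put
$$
H^d_\van(Z)=\Ker\bigl(H^d(Z)\to H^{d+2r}(X)(r)\bigr).
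$$
Fix a prime $\ell$, which may be $p$.

\begin{thr}\label{A}
Every Jordan block of $N$ on $H^d_\van(Z)$ has center $d-1$, $d$ or $d+1$. In particular the kernel of $N$ on $H^d_\van(Z)$ has weights at most $d+1$.
\end{thr}

Thus the local $L$-factor of $H^d_\van(Z)$ has no pole with $\mathrm{Re}(s)>(d+1)/2$. For a unitary cuspidal automorphic representation, Jacquet and Shalika \cite{JS} exclude poles on the boundary line as well. Our main result is that, for vanishing cohomology, this boundary case contains the entire conjecture.

\begin{thr}\label{B}
The following statements, with varieties ranging over all finite extensions of $K$, are equivalent.
\begin{itemize}
\item[\rm(a)] The weight-monodromy conjecture holds for every smooth projective variety.
\item[\rm(b)] The complex \eqref{CS} is exact for every projective strictly semistable $\mathcal Z$.
\item[\rm(c)] For every $d$ and every smooth ample divisor $D$ in a smooth projective variety of dimension $d+1$, the kernel of $N$ on $H^d_\van(D)$ has no part of weight $d+1$.
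\end{itemize}
If $\ell\ne p$, they are also equivalent to:
\begin{itemize}
\item[\rm(d)] For every such $D$ of odd dimension $2n-1$, the representation $H^{2n-1}_\van(D)(n)$ has no nonzero Galois invariant. Equivalently, the local $L$-factor of $H^{2n-1}_\van(D)$ has no pole at the central point $s=n$.
\end{itemize}
\end{thr}

We do not prove (c), so the conjecture itself remains open. The equivalence of (a) and (b) is a familiar consequence of taking products with Tate curves. What is new in Theorem \ref{B} is that any counterexample can be moved into vanishing cohomology, and onto the boundary allowed by Theorem \ref{A}. We also obtain an unconditional statement about \eqref{CS}: if the ambient variety $X$ satisfies the conjecture, the complex for $Z$ is exact in every weight other than $d+1$ (Corollary \ref{exact}).

Both proofs use a one-sided bound for the middle cohomology of a smooth affine variety, Proposition \ref{affine}. The closest earlier work is the local weight-monodromy theorem of Hansen and Zavyalov \cite{HZ}. Combined with Artin vanishing, it gives such a bound, for $\ell\ne p$, on affinoids that are \'etale over a polydisk. We deduce the bound instead from \cite{Sc} and \cite{BKV}, using the splitting principle and Jouanolou's affine bundles. The specialization lemma needed for this is an analogue of the Andreotti--Narasimhan theorem on the homology of Runge pairs. The passage from vector bundles to divisors is the usual Cayley trick.

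Section 2 fixes the cohomology theories and the linear algebra. Section 3 treats affine varieties. In section 4 we prove Theorem \ref{A} and construct the boundary classes. In section 5 we compute the homology of \eqref{CS} and complete the proof of Theorem \ref{B}.

\section{Notation and setting}

Varieties are over $\Kb$ unless stated otherwise, and we enlarge $K$ whenever a field of definition is needed. Let $\Lambda=\Q_\ell$ if $\ell\neq p$, and let $\Lambda$ be the completion of $\Q_p^{\rm nr}$ if $\ell=p$.

A \emph{module} is a finite dimensional graded $\Lambda$-space $V=\bigoplus_w V_w$ with an endomorphism $N$ of degree $-2$. We call $w$ the weight, and put $V(a)_w=V_{w+2a}$. Every module is a direct sum of \emph{blocks}, with homogeneous bases $v,Nv,\dots,N^{k-1}v$ where $N^kv=0$. We write $V\ge n$ (resp.\ $V\le n$) if all blocks have center at least (resp.\ at most) $n$. If both hold, $V$ is \emph{pure of weight $n$}.

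\begin{lmm}\label{linear}
\begin{itemize}
\item[\rm(1)] $V\ge n$ (resp.\ $V\le n$) if and only if $N^i:V_{n+i}\to V_{n-i}$ is surjective (resp.\ injective) for all $i\ge1$.
\item[\rm(2)] The condition $V\ge n$ passes to quotients and extensions. The condition $V\le n$ passes to submodules and extensions.
\item[\rm(3)] A morphism between pure modules of weight $n$ has kernel and cokernel pure of weight $n$. Tensor products of pure modules are pure, and the weights add.
\item[\rm(4)] If $V\le n$, then $\Ker N$ has weights $\le n$. If $V\ge n$, then $\Coker N$ has weights $\ge n$.
\end{itemize}
\end{lmm}

\begin{proof}
Statements (1) and (4) are checked on one block. Statement (2) and the first half of (3) follow from (1). The second half of (3) is the Clebsch--Gordan rule.
\end{proof}

For a smooth variety $U$, let $H^m(U)$ be its $\ell$-adic cohomology if $\ell\ne p$, and its Hyodo--Kato cohomology if $\ell=p$. We regard it as a module by passing to the associated graded for the Frobenius weights, which is an exact operation. If $U$ has pure dimension $n$, we put $H^m_c(U)=H^{2n-m}(U)^\vee(-n)$. The weight-monodromy conjecture says that $H^m(X)$ is pure of weight $m$ when $X$ is smooth and projective.

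We use the following results.
\begin{itemize}
\item[(I)] The conjecture holds for smooth scheme-theoretic complete intersections in a smooth projective toric variety. This is \cite{Sc} for $\ell\ne p$ and \cite{BKV} for $\ell=p$.
\item[(II)] For $\ell=p$, the theory $H^*$ is induced by a monoidal realization of the category $\mathrm{RigDA}(\mathbb C_p)$ of rigid analytic motives. After extension of scalars to $\mathbb C_p$ it becomes overconvergent de Rham cohomology \cite{BKV}, \cite{BGV}. Compact motives and their morphisms descend to finite extensions of $K$ \cite{AGV}, so they give modules and morphisms of modules.
\end{itemize}

For every $\ell$ we therefore have homotopy invariance, the K\"unneth and projective bundle formulas, Gysin sequences and Poincar\'e duality in the category of modules. The weak and hard Lefschetz theorems hold by comparison with singular cohomology. So does the vanishing of $H^m(U)$ for $U$ affine and $m>\dim U$.

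\section{Cohomology of affine varieties}

We first replace a smooth affine variety by a complete intersection, without changing its middle cohomology.

\begin{lmm}\label{split}
Let $U$ be smooth and affine of pure dimension $n$, and put $e=n(n-1)/2$. There is a smooth affine variety $U'$ of dimension $n+2e$ such that
$$
H^{n+2e}(U')\cong H^n(U)(-e),
$$
and such that the class of $\Omega^1_{U'}$ in $K_0(U')$ is an integral combination of line bundles.
\end{lmm}

\begin{proof}
Let $U'$ parametrize a point $x\in U$ together with an ordered decomposition of the cotangent space at $x$ into $n$ lines. It is the quotient of the frame bundle by the diagonal torus, so it is smooth and affine of dimension $n+2e$. The pullback of $\Omega^1_U$ is a sum $\bigoplus L_i$ of line bundles, and $\Omega^1_{U'/U}=\bigoplus_{i\ne j}L_i\otimes L_j^{-1}$. This proves the assertion about $K_0$.

The map from $U'$ to the bundle of complete flags is Zariski locally trivial with fiber $\A^e$. Hence $H^m(U')$ is a sum of copies of $H^{m-2a}(U)(-a)$ with $0\le a\le e$, and $a=e$ occurs once. For $m=n+2e$, the terms with $a<e$ vanish because $U$ is affine.
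\end{proof}

\begin{lmm}\label{ci}
Let $U'$ be a smooth connected affine variety such that $[\Omega^1_{U'}]$ is an integral combination of line bundles. Then there are a product $P$ of projective spaces and sections $f_0,\dots,f_c$ of very ample line bundles on $P$, with $c=\dim P-\dim U'$, such that
$$
U'\cong\{f_1=\dots=f_c=0,\ f_0\ne0\}
$$
as schemes.
\end{lmm}

\begin{proof}
Let $J_a\subset\PP^a\times\PP^a$ be the affine open set $\sum x_jy_j\ne0$. Given a line bundle $L$ on $U'$ and $a\gg0$, choose sections $x_0,\dots,x_a$ of $L$ and $y_0,\dots,y_a$ of $L^{-1}$ with $\sum x_jy_j=1$. They define a map $U'\to J_a$ under which $\OO(1,0)$ and $\OO(0,1)$ pull back to $L$ and $L^{-1}$. The pullback of $[\Omega^1_{J_a}]$ is $(a+1)([L]+[L^{-1}])-2$.

Write $[\Omega^1_{U'}]=\sum m_i[L_i]$, and make this construction for each $L_i$ with $a_i\ge|m_i|$. Together with a closed immersion into $\A^b$, we obtain a closed immersion
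$$
U'\hookrightarrow P^\circ=\A^b\times\prod_iJ_{a_i}\ \subset\ P=\PP^b\times\prod_i(\PP^{a_i}\times\PP^{a_i}).
$$
Let $I$ be its ideal. Then
$$
[I/I^2]=b+\sum_i\Bigl((a_i+1-m_i)[L_i]+(a_i+1)[L_i^{-1}]-2\Bigr).
$$
Adding a zero coordinate increases $b$ by one and adds a trivial summand to $I/I^2$. Projective modules with the same class in $K_0$ are stably isomorphic. So for $b$ large, $I/I^2\cong\bigoplus_j\mathcal L_j|_{U'}$ with line bundles $\mathcal L_j$ on $P$.

As $P^\circ$ is affine, this isomorphism lifts to a map $\bigoplus_j\mathcal L_j|_{P^\circ}\to I$. Let $I'$ be its image. By Nakayama's lemma there is $g\in1+I$ with $gI\subset I'$. Then $U'$ is the subscheme of $P^\circ\times\A^1$ defined by $I'$ and $yg-1$, where $y$ is the new coordinate.

Replace $P^\circ\subset P$ by $P^\circ\times\A^1\subset P\times\PP^1$. Now $U'$ is cut out in $P^\circ$ by $c$ sections of line bundles that come from $P$. Moreover $P^\circ=\{f_0\ne0\}$ for a section $f_0$ of $\OO(1,\dots,1)$. After multiplication by a high power of $f_0$, the $c$ sections extend to sections of very ample bundles on $P$.
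\end{proof}

$$\ast\ \ast\ \ast$$

The next lemma compares a fiber of an affine family with the fibers that are $p$-adically close to it. Nothing is assumed about the family at infinity.

\begin{lmm}\label{runge}
Let $S\subset\A^1$ be a Zariski neighborhood of $0$, and let $f:\mathcal U\to S$ be smooth and affine of relative dimension $n$, with fibers $U_t$. Let $g:\mathcal U\to Y$ be a morphism to a smooth projective variety. For every $t\in\Kb$ close enough to $0$, there is a surjection of modules
$$
\rho_t:H^n(U_t)\to H^n(U_0)\qquad\text{with}\qquad\rho_t\circ g_t^*=g_0^*.
$$
If $\ell\ne p$, it is induced by a map of Galois representations over a finite extension of $K$.
\end{lmm}

\begin{proof}
\emph{The case $\ell\ne p$.} Put $\mathcal F=R^nf_!\Q_\ell$. By Artin vanishing, $Rf_!\Q_\ell[n+1]$ lies in perverse degrees $\ge0$ \cite[4.1.2]{BBD}. So it lies in ordinary degrees $\ge-1$, and its costalk at $0$ lies in degrees $\ge0$. Hence $\mathcal F$ has no section supported at $0$. In other words, $\mathcal F_0$ embeds in the invariants of the local inertia group at $0$ on the generic stalk.

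Choose a disk around $0$ such that $\mathcal F$ is lisse on the punctured disk, and choose a stable lattice. Algebraic Puiseux series converge near $0$. So, after shrinking the disk, the covering that trivializes the lattice modulo $\ell$ is geometrically a disjoint union of Kummer coverings. Each of these is a punctured disk on which the monodromy group is pro-$\ell$. Connected Galois coverings of a punctured disk of degree prime to $p$ are geometrically Kummer, as follows from \cite[6.3.5]{Be}.

The geometric monodromy of $\mathcal F$ on the punctured disk is therefore the image of the local inertia group. Its invariants form a geometrically constant subsheaf. Taking the stalk at $t$ gives a Galois equivariant injection
$$
H^n_c(U_0)=\mathcal F_0\hookrightarrow\mathcal F_t=H^n_c(U_t).
$$
It commutes with the morphism from $\mathcal F$ to the geometrically constant sheaf $H^n(Y)^\vee(-n)$ given by $g^*$ and the trace. Let $\rho_t$ be its dual.

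\medskip

\emph{The case $\ell=p$.} Embed $U_0$ in an affine space, and let $B_R\subset U_0^{\rm an}$ be the affinoid where all coordinates have absolute value $\le R$. The motive $M(U_0^{\rm an})$ is the colimit of the $M(B_R)$. It is dualizable, hence compact. So for some $B=B_R$ the map $M(B)\to M(U_0^{\rm an})$ has a section $\sigma$. Fix $R'>R$ and put $B'=B_{R'}$.

Let $\mathbb D$ run through the closed disks around $0$, with coordinate $T$. The ring $\varinjlim_{\mathbb D}\OO(B'\times\mathbb D)$ is henselian along $T$, with quotient $\OO(B')$. Since $f$ is smooth and affine, the inclusion $B'\subset U_0^{\rm an}$ extends, for $\mathbb D$ small, to a morphism
$$
s:B'\times\mathbb D\to\mathcal U^{\rm an}
$$
over $S^{\rm an}$. For $t\in\mathbb D(\Kb)$ put $\rho_t=\sigma^*\circ(s_t|_B)^*$. This is a morphism of modules by (II), and $\rho_0$ is the identity. The map $g\circ s$ is a homotopy parametrized by a disk, so $\rho_t\circ g_t^*=g_0^*$.

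Surjectivity can be checked in de Rham cohomology. Choose algebraic $n$-forms on $U_0$ whose classes are a basis of $H^n_{\rm dR}(U_0)$. Since $\mathcal U$ is affine, they lift to relative $n$-forms $\omega_j$ on $\mathcal U$. The map $t\mapsto s_t^*\omega_j$ is continuous with values in the Banach space $\Omega^n(B')$.

Let $B^\circ\subset B'$ be the Stein open set where all coordinates have absolute value $<R'$. The space $H^n_{\rm dR}(B^\circ)$ is finite dimensional \cite{GK}. It is the cokernel of a continuous map of Fr\'echet spaces, so it is separated by the open mapping theorem. The class map from $\Omega^n(B')$ to the overconvergent cohomology of $B$ factors through it, and is therefore continuous. It follows that $\rho_t[\omega_j|_{U_t}]$ tends to $[\omega_j|_{U_0}]$ as $t\to0$. For $t$ small these vectors are still a basis.
\end{proof}

\begin{prp}\label{affine}
If $U$ is smooth and affine of pure dimension $n$, then $H^n(U)\ge n$ and $H^n_c(U)\le n$.
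\end{prp}

\begin{proof}
The two assertions are dual. We may take $U$ connected and $n\ge1$. By Lemmas \ref{split} and \ref{ci} we may assume that
$$
U=\{f_1=\dots=f_c=0,\ f_0\ne0\}\subset P.
$$
Let $h_j$ be a general section of the line bundle of $f_j$, and put
$$
Z_t=\{f_j+th_j=0\ \text{ for }1\le j\le c\},\qquad Z'_t=Z_t\cap\{f_0+th_0=0\}.
$$
By Bertini's theorem, for all but finitely many $t$ these are smooth complete intersections of dimensions $n$ and $n-1$. The varieties $U_t=Z_t\setminus Z'_t$ form an affine family with $U_0=U$. By the Jacobian criterion it is smooth over a Zariski neighborhood of $0$. By Lemma \ref{runge}, with $Y$ a point, $H^n(U)$ is a quotient of $H^n(U_t)$ for small $t\ne0$.

Consider the Gysin sequence
$$
H^n(Z_t)\to H^n(U_t)\to H^{n-1}(Z'_t)(-1)\to H^{n+1}(Z_t).
$$
By (I), its first term is pure of weight $n$ and its last two terms are pure of weight $n+1$. So $H^n(U_t)$ is an extension of a pure module of weight $n+1$ by a quotient of a pure module of weight $n$. Lemma \ref{linear} gives $H^n(U_t)\ge n$, and hence $H^n(U)\ge n$.
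\end{proof}

\section{Vanishing cohomology}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\mathcal E$ be the ample bundle whose section defines $Z$. On the projective bundle of rank one quotients of $\mathcal E$, this section gives a section of the ample line bundle $\OO(1)$. Its nonvanishing locus $U$ is smooth and affine of dimension $n=d+2r-1$, and $U\to X\setminus Z$ is a bundle of affine spaces. The Gysin sequence becomes
$$
H^n(U)\to H^d(Z)(-r)\to H^{d+2r}(X).
$$
Thus $H^d_\van(Z)(-r)$ is a quotient of $H^n(U)$. Proposition \ref{affine} gives $H^d_\van(Z)\ge d-1$.

By the Bloch--Gieseker theorem \cite{BG}, multiplication by $c_r(\mathcal E)$ is an isomorphism from $H^d(X)$ to $H^{d+2r}(X)(r)$. So there is an orthogonal decomposition
\begin{equation}\label{decomp}
H^d(Z)=H^d(X)\oplus H^d_\van(Z),
\end{equation}
and $H^d_\van(Z)\cong H^d_\van(Z)^\vee(-d)$. This duality exchanges the centers $c$ and $2d-c$. Hence $H^d_\van(Z)\le d+1$. The statement about $\Ker N$ is Lemma \ref{linear}(4).
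\end{proof}

$$\ast\ \ast\ \ast$$

We turn to the boundary weight. A class that violates the conjecture on a projective variety lifts to the compactly supported cohomology of an affine open set, where Proposition \ref{affine} prevents it from being killed by $N$. The exterior product of the lift with its image under $N$ will be the class we want.

\begin{prp}\label{boundary}
Suppose that the weight-monodromy conjecture fails for some smooth projective variety. Then there are a smooth projective variety $Y$ of some dimension $2m$, an ample divisor on $Y$ with complement $U_0$, and a nonzero class $z\in H^{2m}_c(U_0)$ of weight $2m$, such that $Nz=0$ and $z$ maps to zero in $H^{2m}(Y)$.
\end{prp}

\begin{proof}
Let $d$ be the least degree in which the conjecture fails, say for a connected variety $X$. Hard Lefschetz and the minimality of $d$ give $\dim X\ge d$. By the Lefschetz theorems, $H^d(X)$ is a direct summand of the cohomology of a smooth linear section of dimension $d$. So we may assume that $\dim X=d$.

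Choose a smooth ample divisor $D\subset X$ and put $U=X\setminus D$. We have an exact sequence
\begin{equation}\label{VWP}
0\to V\to H^d_c(U)\to Q\to0,
\end{equation}
where $V=H^{d-1}(D)/H^{d-1}(X)$ and $Q$ is the primitive part of $H^d(X)$. By the minimality of $d$, the module $V$ is pure of weight $d-1$. The complement $H^{d-2}(X)(-1)$ of $Q$ in $H^d(X)$ is pure of weight $d$, so $Q$ is not. Poincar\'e duality gives $\dim Q_{d+i}=\dim Q_{d-i}$. Hence there are $i\ge1$ and $0\ne\alpha\in Q_{d+i}$ with $N^i\alpha=0$.

Let $E$ be a Tate curve, and put $T=\mathrm{Sym}^{i-1}H^1(E)$ and $m=d+i-1$. The module $T$ is pure of weight $i-1$. It has a basis $e_a=N^ae_0$, $0\le a\le i-1$, with $e_a$ of weight $2(i-1-a)$. The element
$$
\beta=\sum_{a=0}^{i-1}(-1)^aN^a\alpha\otimes e_{i-1-a}\ \in\ Q\otimes T
$$
is nonzero, has weight $m+1$, and satisfies $N\beta=0$.

Tensor \eqref{VWP} with $T$, and lift $\beta$ to an element $b\in H^d_c(U)\otimes T$ of weight $m+1$. Then $Nb$ lies in $V\otimes T$. This module is pure of weight $m-1$, so
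$$
N^2:(V\otimes T)_{m+1}\to(V\otimes T)_{m-3}
$$
is bijective. We can therefore change the lift so that $N^2b=0$.

Put
$$
U_1=U\times(E\setminus\{0\})^{i-1}\ \subset\ Y_1=X\times E^{i-1}.
$$
This is the complement of an ample divisor, and it has dimension $m$. Since $H^1_c(E\setminus\{0\})=H^1(E)$, the module $H^d_c(U)\otimes T$ is a submodule of $H^m_c(U_1)$. By Proposition \ref{affine} and Lemma \ref{linear}(1), $N$ is injective on its part of weight $m+1$. So $Nb\ne0$. On the other hand $Nb\in V\otimes T$ maps to zero in $H^m(Y_1)$.

Now take $Y=Y_1\times Y_1$, $U_0=U_1\times U_1$, and
$$
z=b\otimes Nb-Nb\otimes b\ \in\ H^m_c(U_1)\otimes H^m_c(U_1)\subset H^{2m}_c(U_0).
$$
The elements $b$ and $Nb$ are nonzero of weights $m+1$ and $m-1$. So $z$ is nonzero of weight $2m$. Since $N^2b=0$, we get $Nz=Nb\otimes Nb-Nb\otimes Nb=0$. Each term of $z$ has a factor $Nb$, so $z$ maps to zero in $H^{2m}(Y)$.
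\end{proof}

\begin{crl}\label{smooth}
If {\rm(a)} of Theorem \ref{B} fails, then {\rm(c)} fails. If moreover $\ell\ne p$, then {\rm(d)} fails.
\end{crl}

\begin{proof}
Take $Y$, $U_0$ and $z$ as in Proposition \ref{boundary}. Write $U_0=\{s_0\ne0\}$ for a section $s_0$ of a very ample line bundle. Let $s_1$ be a section of the same bundle with smooth zero scheme. Then $D_t=\{s_0+ts_1=0\}$ is smooth for all but finitely many $t$.

The varieties $U_t=Y\setminus D_t$ form a smooth affine family over $\A^1$, with a map to $Y$. For $t\ne0$ small, the dual of Lemma \ref{runge} gives an injection
$$
H^{2m}_c(U_0)\hookrightarrow H^{2m}_c(U_t)
$$
compatible with the maps to $H^{2m}(Y)$. So the image of $z$ is a nonzero element of
$$
\Ker\bigl(H^{2m}_c(U_t)\to H^{2m}(Y)\bigr)=H^{2m-1}(D_t)/H^{2m-1}(Y)\cong H^{2m-1}_\van(D_t).
$$
It is killed by $N$ and has weight $2m=\dim D_t+1$. Thus (c) fails.

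Now let $\ell\ne p$, and put $n=2m$. Enlarge $K$ so that inertia acts unipotently, and let $q$ be the order of the residue field. By Proposition \ref{boundary}, Frobenius has an eigenvalue $\mu$ of weight $n$ on the inertia invariants of $\Ker(H^n_c(U_0)\to H^n(Y))$. By \eqref{VWP} and the K\"unneth formula, $\mu$ is a product of Frobenius eigenvalues of smooth projective varieties. So $\mu$ and its complex conjugate $q^n/\mu$ are algebraic integers.

Any $n$-th root $\pi$ of $q^n/\mu$ is a Weil $q$-integer of weight one. By Honda--Tate theory \cite{Ta}, a power of $\pi$ is a Frobenius eigenvalue of a CM abelian variety $A$ with good reduction over a finite extension of $K$. Enlarge $K$ again, and replace $q$, $\mu$ and $\pi$ by the corresponding powers. Choose a smooth projective curve $\Gamma$, with a rational point $x$, whose Jacobian has $A$ as an isogeny factor. Then $\pi$ is an eigenvalue on the inertia invariants of $H^1_c(\Gamma\setminus\{x\})=H^1(\Gamma)$.

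Replace $U_0\subset Y$ by $U_0\times(\Gamma\setminus\{x\})^n\subset Y\times\Gamma^n$. The dimension is now $2n$, and $\mu\pi^n=q^n$ is an eigenvalue on the inertia invariants of $\Ker(H^{2n}_c(U_0)\to H^{2n}(Y))$. As above, this kernel embeds Galois equivariantly in $H^{2n-1}_\van(D_t)$ for a smooth ample divisor $D_t$. Thus (d) fails.
\end{proof}

\section{Exactness of the sequence}

Let $\mathcal Z$ be proper and strictly semistable of relative dimension $d$. As in \cite{CT}, the complex \eqref{CS} is obtained by splicing two long exact sequences that are compatible with weights:
\begin{align}
&\cdots\to H^m_{Z_s}(\mathcal Z)\to H^m(Z_s)\to A^m\to H^{m+1}_{Z_s}(\mathcal Z)\to\cdots,\label{loc}\\
&\cdots\to A^m\to H^m(Z)\xrightarrow{N}H^m(Z)(-1)\to A^{m+1}\to\cdots.\label{wang}
\end{align}
For $\ell\ne p$, the group $A^m$ is the cohomology of $Z$ over the maximal unramified extension of $K$, and these are the localization and Wang sequences. For $\ell=p$ see \cite{BGV}. The group $H^m(Z_s)$ has weights $\le m$. The group $H^m_{Z_s}(\mathcal Z)\cong H^{2d+2-m}(Z_s)^\vee(-d-1)$ has weights $\ge m$.

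The weight argument of \cite[\S5]{CT} computes the homology of \eqref{CS} even when purity is not known. Put
$$
K^m=\bigl(\Ker N\text{ on }H^m(Z)\bigr)_{>m},\qquad
C^m=\bigl(\Coker N\text{ on }H^m(Z)\bigr)_{<m}(-1),
$$
where the subscripts select weights.

\begin{lmm}\label{homology}
The homology groups of \eqref{CS} at $H^m(Z)$, $H^m(Z)(-1)$, $H^{m+2}_{Z_s}(\mathcal Z)$ and $H^{m+2}(Z_s)$ are respectively $K^m$, $C^m$, $K^{m+1}$ and $C^{m+1}$.
\end{lmm}

\begin{proof}
By \eqref{loc} and the weight bounds, the image of $H^m(Z_s)$ in $A^m$ is $A^m_{\le m}$. Also $A^m_{>m}$ maps isomorphically onto the kernel of $H^{m+1}_{Z_s}(\mathcal Z)\to H^{m+1}(Z_s)$. By \eqref{wang} we have
$$
0\to\bigl(\Coker N\text{ on }H^{m-1}(Z)\bigr)(-1)\to A^m\to\bigl(\Ker N\text{ on }H^m(Z)\bigr)\to0.
$$
So the map $A^m_{\le m}\to\Ker N$ has kernel $C^{m-1}$ and cokernel $K^m$. These are the homology groups at $H^m(Z_s)$ and $H^m(Z)$. The map from the left term to $A^m/A^m_{\le m}$ has the same kernel and cokernel. These are the homology groups at $H^{m-1}(Z)(-1)$ and $H^{m+1}_{Z_s}(\mathcal Z)$.
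\end{proof}

\begin{crl}\label{exact}
Let $Z\subset X$ be as in Theorem \ref{A}, and assume that $H^j(X)$ is pure of weight $j$ for $j\le d$. For any proper strictly semistable model of $Z$, the complex \eqref{CS} is exact in every weight other than $d+1$.
\end{crl}

\begin{proof}
In the proof of Theorem \ref{A} we saw that $X\setminus Z$ has the cohomology of an affine variety of dimension $d+2r-1$. By the Gysin sequence and duality, $H^j(Z)=H^j(X)$ for $j<d$. Hence $H^j(Z)$ is pure of weight $j$ for $j<d$, and by Poincar\'e duality also for $j>d$. So $K^j=C^j=0$ for $j\ne d$. By \eqref{decomp}, Theorem \ref{A} and Lemma \ref{linear}(4), both $K^d$ and $C^d$ are concentrated in weight $d+1$. Now apply Lemma \ref{homology}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Under (a), all $K^m$ and $C^m$ vanish, which gives (b).

Assume (b), and let $D$ be as in (c). By de Jong's theorem \cite{dJ}, after a finite extension of $K$ there is an alteration $D'\to D$ such that $D'$ has a projective strictly semistable model. Then $H^d(D)$ embeds in $H^d(D')$, and by Lemma \ref{homology} the kernel of $N$ on $H^d(D')$ has weights $\le d$. This gives (c).

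Statement (c) implies (a) by Corollary \ref{smooth}.

Finally let $\ell\ne p$. A Galois invariant of $H^{2n-1}_\van(D)(n)$ gives a class of weight $2n$ killed by $N$, so (c) implies (d). Statement (d) implies (a) by Corollary \ref{smooth}.
\end{proof}

\end{document}
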